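\documentclass[11pt,leqno,oneside,letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\rg}{\mathrm{rg}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\qedsymbol}{$\diamondsuit$}

\begin{document}

\title[Character varieties, homology cobordism]{Character varieties, instantons, and the homology cobordism group}
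\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification:} 57K31, 57K32, 57K41, 11G50.\\
{\em Key words and phrases: character variety, simplicial volume, homology cobordism, instanton.}}

\begin{abstract}
We show that, for suitable long Dehn surgeries on a hyperbolic knot, every irreducible character coming from the rational-geometric subvariety has a Galois conjugate of nearly maximal volume. Combining this with an instanton argument, we prove that simplicial volume is unbounded on the homology cobordism group: for every $R$ there is a subgroup $\BZ^\infty$ in which no nonzero class contains a homology sphere of simplicial volume at most $R$. In particular the quotient of the homology cobordism group by graph homology spheres has infinite rank.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

All manifolds in this paper are smooth and oriented, and $-N$ stands for $N$ with the opposite orientation. A {\em homology sphere} is a closed $3$-manifold with the integral homology of $S^3$. We write $\|N\|$ for the simplicial volume of a closed $3$-manifold $N$, and $v_3$ for the volume of the regular ideal tetrahedron. Thus $v_3\|N\|=\vol(N)$ when $N$ is hyperbolic, $\|N\|=0$ when $N$ is a graph manifold, and $\|\cdot\|$ is additive under connected sum. See \cite{Gr,Th} for these facts.

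For a compact connected manifold $W$, let $X(W)$ be the variety of $SL_2(\BC)$-characters of $\pi_1(W)$. It is defined over $\BQ$, so it has both $\BC$-components and $\BQ$-components. The group $\Aut(\BC)$ of field automorphisms of $\BC$ acts on representations entry by entry, and hence on $X(W)$. The images of a representation or of a character under this action are its {\em Galois conjugates}. A representation $\rho:\pi_1(N)\to SL_2(\BC)$ of a closed $3$-manifold group has a {\em volume} $v(N,\rho)\in\BR$, whose properties are recalled in Subsection \ref{prelim}.

Let $K$ be a knot in $S^3$ with exterior $M$, meridian $\mu$ and longitude $\lambda$. For $n\geq 0$ we denote by $Y_n$ the homology sphere obtained by $(-1/n)$-surgery on $K$. Its fundamental group is the quotient of $\pi_1(M)$ by the relation $\mu=\lambda^n$, and we regard $X(Y_n)$ as a subset of $X(M)$.

\subsection{Rational-geometric subvariety}
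Suppose that $K$ is hyperbolic. Following L\^e and Zhang \cite{LZ}, we let $X^\rg(M)$ be the {\em rational-geometric subvariety} of $X(M)$, formed by those $\BQ$-components which pass through a discrete faithful character. It lies in $X^\irr(M)$, the union of the components containing an irreducible character.

The method of \cite{LZ} is to study the volume function on a curve through a discrete faithful character, and to reach the rest of $X^\rg(M)$ by the action of $\Aut(\BC)$. There the objects moved by $\Aut(\BC)$ are whole components. Moving individual points instead, we obtain the following.

\begin{thm}\label{conjugates}
Let $K$ be a hyperbolic knot in $S^3$ with exterior $M$, and let $\ve>0$. There is an integer $d\geq 1$ with the following property. If $n$ is a positive multiple of $d$ and $\rho:\pi_1(Y_n)\to SL_2(\BC)$ is an irreducible representation with character in $X^\rg(M)$, then
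$$|v(Y_n,\phi\circ\rho)|>\vol(M)-\ve\quad\text{for some }\phi\in\Aut(\BC).$$
\end{thm}

The theorem applies in particular to representations into $SU(2)$, whose own volume is zero. We use it to bound simplicial volume from below on homology cobordism classes, and then draw a consequence for knot concordance.

\subsection{Homology cobordism}
Let $\Theta^3$ be the homology cobordism group of homology spheres. For $x\in\Theta^3$ put
$$\|x\|=\inf\{\|Z\| : Z \text{ is a homology sphere representing } x\}.$$
This function is subadditive, and it vanishes on the subgroup $\Theta^3_{\rm gr}$ generated by graph homology spheres. The problem we settle is whether it is bounded, that is, whether there is a constant $R$ such that every homology sphere is homology cobordant to one of simplicial volume at most $R$.

For $a\in\BZ$ let $aY$ be the connected sum of $|a|$ copies of $Y$ or of $-Y$, according to the sign of $a$. Our main result is the following.

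\begin{thm}\label{main}
Let $K$ be a hyperbolic knot in $S^3$ with exterior $M$. Assume that
\newline
(1) $X^\irr(M)=X^\rg(M)$, and
\newline
(2) $K$ can be turned into the left-handed trefoil by a sequence of crossing changes, each from negative to positive.
\newline
Let $\ve>0$, and let $d$ be given by Theorem \ref{conjugates}. Let $n_1<\dots<n_r$ be positive multiples of $d$ and $a_1,\dots,a_r$ nonzero integers, where $r\geq1$. Then every closed $3$-manifold $Z$ which is $\BZ_2$-homology cobordant to $a_1Y_{n_1}\#\cdots\#a_rY_{n_r}$ satisfies
$$v_3\|Z\|>\vol(M)-\ve.$$
\end{thm}

The estimate is sharp, since $v_3\|Y_n\|\leq\vol(M)$ for every $n$ \cite{Th}. So the classes $[Y_{k!}]$ satisfy $v_3\|[Y_{k!}]\|\to\vol(M)$ as $k\to\infty$.

It was shown only recently, by Mares, Nozaki and Taniguchi \cite{MNT}, that $\|\cdot\|$ is not identically zero, so that $\Theta^3_{\rm gr}\ne\Theta^3$. They extend an $SU(2)$-representation over a homology cobordism by instanton theory, pass from it to an $SL_2(\BC)$-representation of nonzero volume, and compare the volumes at the two ends. Our proof follows this outline, which is theirs. Their criterion \cite[Theorem 1.3]{MNT} requires that the invariant $r_0$ of \cite{NST} be realized by a unique representation, and the example they focus on is the $1/2$-surgery on the mirror of $5_2$. Theorem \ref{conjugates} removes the need to know which representation extends, because under condition (1) any nontrivial one will do. This is what allows us to use knots of arbitrarily large volume.

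Such knots do satisfy the two conditions.

\begin{thm}\label{2-bridge}
There are hyperbolic $2$-bridge knots of arbitrarily large volume which satisfy conditions (1) and (2) of Theorem \ref{main}.
\end{thm}

Given $R\geq0$, apply Theorem \ref{main} with $\ve=1$ to such a knot with $\vol(M)>v_3R+1$. Taking $Z=S^3$ shows that the classes of $Y_d,Y_{2d},\dots$ are linearly independent. Thus we get

\begin{cor}\label{unbounded}
The function $\|\cdot\|$ is unbounded on $\Theta^3$. Moreover, for each $R\geq 0$ there is a subgroup of $\Theta^3$ isomorphic to $\BZ^\infty$ in which no nonzero class contains a homology sphere of simplicial volume at most $R$.
\end{cor}

\begin{cor}\label{rank}
The group $\Theta^3/\Theta^3_{\rm gr}$ contains a subgroup isomorphic to $\BZ^\infty$.
\end{cor}

The first subgroups $\BZ^\infty$ of $\Theta^3$, found by Furuta \cite{Fu} and by Fintushel and Stern \cite{FS2}, are generated by Seifert fibered spaces. The linear independence of our $Y_n$ in $\Theta^3$ itself is a case of a theorem of Nozaki, Sato and Taniguchi \cite{NST}. Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ} showed that the quotient of $\Theta^3$ by the subgroup generated by Seifert fibered spaces, which lies in $\Theta^3_{\rm gr}$, is infinitely generated. To our knowledge neither corollary was known before.

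\begin{remark}
Theorem \ref{main} does not say how $\|kx\|$ grows with $k$. Nor does it decide whether $\Theta^3$ is {\em generated} by homology spheres of bounded simplicial volume.
\end{remark}

\subsection{Knot concordance}
Since Theorem \ref{main} allows $\BZ_2$-homology cobordisms, it can be applied to double branched covers.

\begin{cor}\label{concordance}
The quotient of the smooth knot concordance group by the subgroup generated by arborescent knots contains a subgroup isomorphic to $\BZ^\infty$.
\end{cor}

{\bf Plan of paper}.
In \S\ref{sec:conj} we prove Theorem \ref{conjugates}, by adding the equidistribution of points of small height to the tools of \cite{LZ}. In \S\ref{sec:cob} we collect the definite $4$-manifolds that come with the surgeries $Y_n$. They are used in \S\ref{sec:red} to reduce Theorem \ref{main} to Proposition \ref{flat}, which produces a flat connection on a definite cobordism with one incoming end and several outgoing ends. That proposition is proved in \S\ref{sec:flat}, the only place where gauge theory enters. Theorem \ref{2-bridge} and Corollary \ref{concordance} are proved in \S\ref{sec:2b}.

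\section{Proof of Theorem \ref{conjugates}}\label{sec:conj}

\subsection{Preliminaries}\label{prelim}
The signed volume of geodesic tetrahedra in $\mathbb H^3$ defines a real cohomology class $\omega$ of degree three of the discrete group $SL_2(\BC)$. For a closed connected $3$-manifold $N$ and a representation $\rho$ of $\pi_1(N)$, one sets $v(N,\rho)=\langle\rho^*\omega,[N]\rangle$. The trivial representation has volume zero. As $\omega$ is represented by a cocycle bounded by $v_3$,
\begin{equation}\label{eq:bound}
|v(N,\rho)|\leq v_3\|N\|.
\end{equation}
If $W$ is a compact connected $4$-manifold with boundary components $N_1,\dots,N_s$ and $\rho$ is a representation of $\pi_1(W)$, then $\sum[N_i]=0$ in $H_3(W)$, so
\begin{equation}\label{eq:stokes}
\sum_{i=1}^s v(N_i,\rho|_{N_i})=0.
\end{equation}

Now let $M$ be the exterior of a hyperbolic knot. For $\gamma\in\pi_1(M)$ let $I_\gamma$ be the function $\chi\mapsto\chi(\gamma)$ on $X(M)$. We need the following known facts.

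\begin{thm}\label{facts}
(1) Every $\BC$-component of $X^\rg(M)$ is carried by some element of $\Aut(\BC)$ onto a $\BC$-component which contains a discrete faithful character.
\newline
Let $X_1$ be a $\BC$-component of $X(M)$ containing a discrete faithful character $\chi_0$.
\newline
(2) $X_1$ is a curve, and $I_\gamma$ is nonconstant on $X_1$ for every nontrivial $\gamma\in\pi_1(\partial M)$.
\newline
(3) There is a continuous real function $v$ on the set of irreducible characters of $X_1$ such that $|v(\chi_0)|=\vol(M)$, and such that $|v(\chi)|=|v(Y_n,\rho)|$ whenever $\chi$ is the character of a representation $\rho$ of $\pi_1(Y_n)$.
\end{thm}

For (1) see \cite[Section 2.1]{LZ}. Part (2) is due to Thurston, see \cite[Proposition 1.1.1]{CGLS}. The function in (3) is the volume of representations of the cusped manifold. It is defined in \cite[Lemma 2.5.2]{Du} and compared with the volume on Dehn fillings in \cite[Lemma 2.5.4]{Du}; see also \cite{Fr} and \cite[Section 2.2]{LZ}. For its continuity see \cite[Section 2]{Du} or \cite{KK}.

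Let $h$ be the absolute logarithmic Weil height on $\mathbb P^1(\oQ)$, where $\oQ\subset\BC$. We use three of its standard properties \cite{BG}. First, $h(x^n)=nh(x)$ for $n\geq1$. Second, $h(x+x^{-1})-2h(x)$ is bounded. Third, if $f$ and $g$ are rational functions on a smooth projective irreducible curve $C$ over $\oQ$ and $f$ is nonconstant, then there is a constant $c$ such that
\begin{equation}\label{eq:height}
h(g(p))\leq c\,h(f(p))+c\quad\text{for all }p\in C(\oQ).
\end{equation}
We also use the equidistribution theorem for points of small height, in the following form.

\begin{thm}\label{equi}
Let $C$ be a smooth projective geometrically irreducible curve over a number field $k\subset\BC$, and let $f\in k(C)$ be nonconstant. Let $p_j\in C(\oQ)$ be distinct points with $h(f(p_j))\to0$. Then the uniform probability measures on the orbits $\Gal(\oQ/k)\,p_j$ converge weakly on $C(\BC)$ to $f^*\nu/\deg f$, where $\nu$ is the Haar probability measure on the unit circle.
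\end{thm}

This is \cite[Theorem 3.1]{Yu} for the ample line bundle $f^*\mathcal O(1)$, equipped with the pullback of the canonical adelic metric. That metric is semipositive, its height function is $h\circ f$, and $C$ has height zero by the projection formula. The case $C=\mathbb P^1$, $f=\mathrm{id}$ is due to Bilu \cite{Bi}.

\subsection{The exceptional characters}
Fix $\ve>0$. By Theorem \ref{facts} (3), each discrete faithful character has an open neighborhood in its $\BC$-component, in the classical topology, which consists of irreducible characters with $|v|>\vol(M)-\ve$. Let $U$ be the union of these neighborhoods. Call an irreducible character in $X^\rg(M)$ {\em exceptional} if it lies in $X(Y_n)$ for some $n\geq1$ and none of its Galois conjugates lies in $U$.

\begin{prop}\label{finite}
There are only finitely many exceptional characters.
\end{prop}

\begin{proof}
Suppose there are infinitely many. The set of exceptional characters is invariant under $\Aut(\BC)$. So by Theorem \ref{facts} (1), infinitely many of them lie on a $\BC$-component $X_1$ which contains a discrete faithful character $\chi_0$. Being a component of a variety defined over $\BQ$, the curve $X_1$ is defined over $\oQ$.

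On $X_1\cap X(Y_n)$ we have $I_{\mu^{-1}\lambda^n}=2$. By Theorem \ref{facts} (2), this intersection is a finite set of points defined over $\oQ$. Hence there are distinct exceptional characters
$$\chi_j\in X_1(\oQ)\cap X(Y_{n_j}),\quad j\geq1,\quad\text{with } n_j\to\infty.$$

Adjoin to the function field $\oQ(X_1)$ a root $L$ of $L^2-I_\lambda L+1$, and let $C$ be the smooth projective curve with the resulting function field. The function $L$ is nonconstant because $I_\lambda$ is. The normalization of $X_1$ in this field is a Zariski open subset $C'$ of $C$, with a finite surjective map $\pi:C'\to X_1$. Choose a number field $k$ over which $X_1$, $C$, $L$ and $\pi$ are all defined, and choose points $p_j\in C'(\oQ)$ over $\chi_j$.

Let $\rho_j$ be a representation of $\pi_1(Y_{n_j})$ with character $\chi_j$. Then $L_j=L(p_j)$ is an eigenvalue of $\rho_j(\lambda)$, and $\rho_j(\mu)=\rho_j(\lambda)^{n_j}$. Therefore
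$$I_\mu(\pi(p_j))=L_j^{n_j}+L_j^{-n_j}.$$
Take heights, and use \eqref{eq:height} with $f=L$ and $g=I_\mu\circ\pi$. We get constants $c,c'$, independent of $j$, such that
$$2n_j\,h(L_j)\leq c\,h(L_j)+c'.$$
So $h(L_j)\to0$, and Theorem \ref{equi} applies with $f=L$. (Height estimates of this kind for Dehn filling points are well known; compare \cite{BMZ,Je}.)

Let $p_0\in C'(\BC)$ be a point over $\chi_0$. The longitude is parabolic in a discrete faithful representation, so $L(p_0)=\pm1$. The set $\pi^{-1}(U\cap X_1)$ contains an open neighborhood $U'$ of $p_0$. Since $L$ is an open map, $L(U')$ contains an arc of the unit circle, and so $U'$ has positive measure for $L^*\nu$. By Theorem \ref{equi}, for large $j$ there is $\sigma\in\Gal(\oQ/k)$ with $\sigma(p_j)\in U'$. Then $\sigma(\chi_j)=\pi(\sigma(p_j))\in U$. As $\sigma$ extends to an automorphism of $\BC$, the character $\chi_j$ is not exceptional. This is a contradiction.
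\end{proof}

\subsection{The choice of $d$}
Let $\chi$ be an exceptional character, and let $\rho$ be a representation of $\pi_1(M)$ with this character. It is irreducible, hence unique up to conjugacy. Also $\rho(\mu)\ne1$, because $\mu$ normally generates $\pi_1(M)$. We have $\chi\in X(Y_n)$ exactly when $\rho(\mu)=\rho(\lambda)^n$. If $\rho(\lambda)$ has infinite order, this holds for at most one $n$. If $\rho(\lambda)$ has finite order, it fails for every multiple $n$ of that order.

By Proposition \ref{finite} we can choose $d$ larger than all the values of $n$ arising in the first case, and divisible by all the orders arising in the second. Let $n$ be a positive multiple of $d$. Then $X(Y_n)$ contains no exceptional character. So if $\rho$ is as in Theorem \ref{conjugates}, there is $\phi\in\Aut(\BC)$ such that the character of $\phi\circ\rho$ lies in $U$. Since $\phi\circ\rho$ is again a representation of $\pi_1(Y_n)$, Theorem \ref{facts} (3) gives $|v(Y_n,\phi\circ\rho)|>\vol(M)-\ve$. Theorem \ref{conjugates} is proved.

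\section{Definite cobordisms between surgeries}\label{sec:cob}

A cobordism from $Y$ to $Y'$ is a compact connected $4$-manifold with boundary $-Y\sqcup Y'$. The two constructions in this section are classical (see \cite{CG,NST}). We go through them because both the signs and the fundamental groups matter later.

\begin{lemma}\label{steps}
Let $K$ be any knot in $S^3$.
\newline
(1) For $0\leq n<n'$ there is a simply connected negative definite cobordism $C_{n,n'}$ from $Y_n$ to $Y_{n'}$.
\newline
(2) For $n\geq1$ there is a compact simply connected negative definite $4$-manifold $B_n$ with boundary $Y_n$.
\end{lemma}

\begin{proof}
Take $n$ copies of the longitude $\lambda$ on concentric tori around $K$. A $(-1)$-surgery on one of them amounts to regluing its torus by a Dehn twist along $\lambda$. So $(-1)$-surgery on all of them changes the filling slope from $\mu$ to $\mu-n\lambda$, and yields $Y_n$.

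Attaching a $(-1)$-framed $2$-handle to $Y_n\times[0,1]$ along one more copy of $\lambda$ therefore gives a cobordism $C_{n,n+1}$ from $Y_n$ to $Y_{n+1}$. The copies have pairwise linking number zero, so its intersection form is $\langle-1\rangle$. Its fundamental group is the quotient of $\pi_1(M)$ by the relations $\mu=\lambda^n$ and $\lambda=1$, which is trivial. Stacking these cobordisms gives (1). For (2), glue a $4$-ball to the end $Y_0=S^3$ of $C_{0,n}$.
\end{proof}

\begin{lemma}\label{E8}
Suppose $K$ satisfies condition (2) of Theorem \ref{main}. Then each $Y_n$, $n\geq1$, bounds a compact simply connected negative definite $4$-manifold whose intersection form has $-E_8$ as an orthogonal summand.
\end{lemma}

\begin{proof}
The $(-1)$-surgery on the left-handed trefoil is the Poincar\'e sphere, oriented as the boundary of the $-E_8$ plumbing. The knot $K$ is obtained from that trefoil by crossing changes from positive to negative.

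Such a change adds a right-handed full twist to two oppositely oriented strands. So it is effected by $(-1)$-surgery on an unknotted circle around these strands. The circle has linking number zero with the knot. Hence the framing of the knot is unchanged, and attaching a $(-1)$-framed $2$-handle along the circle gives a cobordism with form $\langle-1\rangle$ from the $(-1)$-surgery on the old knot to that on the new one.

Attach these cobordisms to the plumbing in turn, and then attach $C_{1,n}$ if $n>1$. The result is built from the $4$-ball with $2$-handles only, and its form is $-E_8\oplus\langle-1\rangle\oplus\cdots\oplus\langle-1\rangle$.
\end{proof}

\section{Proof of Theorem \ref{main} -- a reduction}\label{sec:red}

We deduce Theorem \ref{main} from the next proposition.

\begin{prop}\label{flat}
Let $Y$ be a homology sphere which bounds a compact simply connected negative definite $4$-manifold whose form has $-E_8$ as an orthogonal summand. Let $V$ be a compact connected $4$-manifold such that
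\newline
(1) $H_1(V;\BZ_2)=0$ and $b^+(V)=0$, and
\newline
(2) $\partial V$ consists of one copy of $-Y$, called the incoming end, and $m\geq1$ copies of $Y$.
\newline
Then there is a representation $\pi_1(V)\to SU(2)$ which is nontrivial on the incoming end.
\end{prop}

For $m=1$ this follows from work of Daemi \cite{Da}, which extends a theorem of Taubes \cite{Ta}. The general case is closely related to the cobordism and connected sum inequalities for $r_0$ in \cite{NST}. We give a direct proof in \S\ref{sec:flat}.

Assume the proposition, and let $Z$ be as in Theorem \ref{main}. Reversing all orientations if necessary, we may suppose that $a_r>0$. Put $Y=Y_{n_r}$. By Lemma \ref{E8} it satisfies the hypothesis of Proposition \ref{flat}.

Take a $\BZ_2$-homology cobordism from $a_1Y_{n_1}\#\cdots\#a_rY_{n_r}$ to $Z$, and attach $3$-handles along the spheres of the connected sum. This gives a connected $4$-manifold $W$ with $H_1(W;\BZ_2)=H_2(W;\BZ_2)=0$. Its boundary consists of $Z$, of $a_i$ copies of $-Y_{n_i}$ for each $a_i>0$, and of $|a_i|$ copies of $Y_{n_i}$ for each $a_i<0$. Single out one of the copies of $-Y$, and call it $\partial_0W$.

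Form the double $D=W\cup_Z(-W)$. Since $Z$ is a $\BZ_2$-homology sphere, $H_1(D;\BZ_2)=H_2(D;\BZ_2)=0$. We enlarge $D$ to a manifold $V$ using the pieces of Lemma \ref{steps}:
\begin{itemize}
\item to each component $-Y_n$ of $\partial D$ other than $\partial_0W$, glue a copy of $B_n$;
\item to each component $Y_n$ of $\partial D$ with $n<n_r$, glue a copy of $C_{n,n_r}$.
\end{itemize}
All these gluings are along homology spheres, so $H_1(V;\BZ_2)=0$ and $b^+(V)=0$. The boundary of $V$ consists of $\partial_0W=-Y$ and of at least $a_r$ copies of $Y$. Proposition \ref{flat} now gives a representation $\rho:\pi_1(V)\to SU(2)$ whose restriction $\rho_0$ to $\partial_0W$ is nontrivial.

Consider a component of $\partial W$ other than $Z$ and $\partial_0W$. It is either a copy of some $-Y_{n_i}$, or a copy of $Y_{n_i}$ with $a_i<0$, and in the latter case $n_i<n_r$. In both cases a simply connected manifold has been glued to it inside $V$. So $\rho$ is trivial on it, and so is every Galois conjugate of $\rho$. Applying \eqref{eq:stokes} to $W$, we find
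\begin{equation}\label{eq:equal}
v(Z,\phi\circ\rho|_Z)=v(Y,\phi\circ\rho_0)\quad\text{for all }\phi\in\Aut(\BC).
\end{equation}

A reducible subgroup of $SU(2)$ is abelian and $\pi_1(Y)$ is perfect, so $\rho_0$ is irreducible. By condition (1) its character lies in $X^\rg(M)$. Since $d$ divides $n_r$, Theorem \ref{conjugates} provides $\phi$ with $|v(Y,\phi\circ\rho_0)|>\vol(M)-\ve$. Together with \eqref{eq:bound} and \eqref{eq:equal}, this gives $v_3\|Z\|>\vol(M)-\ve$, as required.

\section{Proof of Proposition \ref{flat}}\label{sec:flat}

\subsection{Instanton moduli spaces}
Our references for anti-self-dual (ASD) connections are \cite{DK} and, for cylindrical ends, \cite{Do}. We normalize the energy of an $SO(3)$-connection so that an ASD connection on a closed $4$-manifold has energy $-p_1/4$. A bubble then carries energy at least $1$. An $SO(3)$-connection on a trivial bundle is regarded as an $SU(2)$-connection. On a $3$-manifold it has a Chern--Simons invariant $\cs\in\BR/\BZ$, which is zero for the trivial connection.

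Fix a Riemannian metric on $Y$. Let $N$ be a compact connected $4$-manifold with $H_1(N;\BZ_2)=0$ and $b^+(N)=0$, whose boundary consists of copies of $Y$. Give $N$ a metric which is a product near the boundary, and let $\widehat N$ be obtained by attaching an end $[0,\infty)\times Y$ to each boundary component. Let $e\in H^2(N;\BZ)$ satisfy $e\cdot e=-2$. Denote by $\cM(N,e)$ the space of gauge equivalence classes of ASD connections of energy $1/2$ on the $SO(3)$-bundle over $\widehat N$ with $w_2\equiv e \bmod 2$, which are asymptotic to the trivial connection on every end.

\begin{thm}\label{moduli}
After an arbitrarily $C^\infty$-small perturbation of the metric, supported in $N$, the space $\cM(N,e)$ is a $1$-manifold with boundary. Its boundary points are the reducible connections. They correspond to the pairs $\pm e'\in H^2(N;\BZ)$ with $e'\equiv e \bmod 2$ and $e'\cdot e'=-2$.
\end{thm}

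This is the moduli space of Fintushel and Stern \cite{FS1}; for the version with cylindrical ends see \cite{Fu,FS2,HK}. Its dimension is $8\cdot\frac12-3(1-b_1+b^+)=1$, as in the closed case, because the limits are trivial connections on homology spheres. The assumption on $H_1(N;\BZ_2)$ excludes reductions to $O(2)$ which are not reductions to $SO(2)$.

We need the usual compactness criterion, with a constant that does not depend on $N$.

\begin{lemma}\label{compact}
There is $\delta\in(0,1/2)$, depending only on the Riemannian manifold $Y$, with the following property. If every connection in $\cM(N,e)$ has energy less than $\delta$ on each end, then $\cM(N,e)$ is compact.
\end{lemma}

\begin{proof}
As $H^1(Y;\BR)=0$, the trivial connection $\theta$ is nondegenerate, and isolated among the flat connections on $Y$. Let $A$ be an ASD connection on $[0,\infty)\times Y$ with limit $\theta$ and energy less than $\delta$. If $\delta$ is small, Uhlenbeck's theorem shows that each slice $A_t$, $t\geq1$, is close to some flat connection modulo gauge. By continuity in $t$, all these slices are close to $\theta$. The decay estimate at a nondegenerate flat connection \cite[Chapter 4]{Do} then bounds the energy of $A$ on $[t,\infty)\times Y$ by $c_1\exp(-c_2t)$, where $c_1,c_2>0$ depend only on $Y$.

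Now take a sequence in $\cM(N,e)$. The total energy is less than $1$, so no bubble forms, and a subsequence converges modulo gauge on compact sets. By the uniform decay, the limit has energy $1/2$ and is asymptotic to $\theta$ on every end. Convergence on compact sets without loss of energy is convergence in $\cM(N,e)$ \cite[Chapter 5]{Do}.
\end{proof}

\subsection{A tree of cobordisms}
Let $N_0$ be the definite manifold bounded by $Y$ in the hypothesis of Proposition \ref{flat}. Define $N_{k+1}$ by gluing a copy of $V$, along its incoming end, to every boundary component of $N_k$. Then $\partial N_k$ consists of $m^k$ copies of $Y$. The gluings are along homology spheres and follow a tree. Hence $H_1(N_k;\BZ_2)=0$, $b^+(N_k)=0$, and $H^2(N_k;\BZ)$ is the orthogonal sum of the second cohomology groups of the pieces. Write
$$H^2(N_k;\BZ)=(-E_8)\oplus P\oplus T,$$
where $P$ is a negative definite lattice and $T$ is the torsion subgroup, which has odd order. Let $e$ be a vector of square $-2$ in the summand $-E_8$. It restricts to zero on the complement of $N_0$.

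Suppose that $e'\equiv e\bmod 2$ and $e'\cdot e'=-2$. The component $e''$ of $e'$ in $-E_8$ is nonzero, so $e''\cdot e''=-2$ and the component in $P$ vanishes. The vectors $(e\pm e'')/2$ lie in the even lattice $-E_8$ and their squares add up to $-2$, so one of them is zero. Thus $e'\in\pm e+T$. Conversely all such classes qualify, because $T=2T$. The number of pairs $\pm e'$ is therefore $|T|$, which is odd.

Choose metrics on $N_0$ and $V$ which are products near the boundary, and give $N_k$ the metric obtained by gluing them. Perturb it as in Theorem \ref{moduli}, by less than $1/k$ in the $C^k$ norm. Then $\cM(N_k,e)$ is a $1$-manifold with an odd number of boundary points, so it is not compact. By Lemma \ref{compact} there is a connection $A_k$ in $\cM(N_k,e)$ which has energy at least $\delta$ on some end of $\widehat N_k$.

\subsection{The flat connection}
The path in the tree from $N_0$ to that end passes through $k$ copies of $V$. On one of them, say $V_k$, the energy of $A_k$ is at most $1/(2k)$.

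Fix a copy $Y'$ of $Y$ in the interior of $V$ which is parallel to the incoming end. The corresponding hypersurface in $V_k$ separates $\widehat N_k$. Let $\Omega_k$ be the side which does not contain $N_0$. It contains the chosen end, so the energy $\kappa_k$ of $A_k$ on $\Omega_k$ satisfies
$$\delta\leq\kappa_k\leq 1/2.$$
The bundle is trivial over $\Omega_k$, and $A_k$ is ASD with trivial limit on every end of $\Omega_k$. By the Chern--Weil formula, $\cs(A_k|_{Y'})\equiv\pm\kappa_k \bmod \BZ$. In particular the distance from $\cs(A_k|_{Y'})$ to $0$ in $\BR/\BZ$ is at least $\delta$.

Identify each $V_k$ with $V$. We now have a sequence of $SU(2)$-connections on $V$, which are ASD for a $C^\infty$-convergent sequence of metrics and whose energies tend to zero. By Uhlenbeck's theorem \cite[Section 4.4]{DK}, a subsequence converges modulo gauge, smoothly on compact subsets of the interior of $V$, to a flat connection $A_\infty$. As $\delta$ does not depend on $k$, we have $\cs(A_\infty|_{Y'})\neq0$. So the holonomy $\pi_1(V)\to SU(2)$ of $A_\infty$ is nontrivial on the incoming end. This proves Proposition \ref{flat}, and with it Theorem \ref{main}.

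\section{Proofs of Theorem \ref{2-bridge} and Corollary \ref{concordance}}\label{sec:2b}

\subsection{Proof of Theorem \ref{2-bridge}}
For integers $b_1,\dots,b_{2g}\geq0$, let $K(b_1,\dots,b_{2g})$ be the boundary of a linear plumbing of $2g$ unknotted annuli, where the $i$-th annulus has $b_i$ full twists, in the direction that makes the crossings of its two edges negative. Up to mirror image, this is the $2$-bridge knot with fraction
$$\frac pq=2b_1-\cfrac{1}{2b_2-\cfrac{1}{\ddots-\cfrac{1}{2b_{2g}}}}$$
(see \cite[Chapter 12]{BuZ}). Here $p=p_{2g}$, where $p_{-1}=0$, $p_0=1$ and $p_j=2b_jp_{j-1}-p_{j-2}$.

Take $b_1=\dots=b_{2g-1}=2$. Consecutive terms $p_j$ are coprime, and $p_j$ is odd for even $j$. So $2p_{2g-1}$ and $p_{2g-2}$ are coprime, and by Dirichlet's theorem we can choose $b_{2g}\geq2$ so that $p$ is prime. Let $K_g$ be the resulting knot and $M_g$ its exterior.

The regular continued fraction of $p/q$ is
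$$[2b_1-1,\,1,\,2b_2-2,\,1,\,\dots,\,2b_{2g-1}-2,\,1,\,2b_{2g}-1].$$
It has $4g-1$ positive terms, of which the first and last exceed $1$. So $K_g$ is not a torus knot, and hence is hyperbolic. Its standard alternating diagram has $4g-1$ twist regions, and the volume is bounded below by an increasing linear function of this number (\cite{La}, \cite[Appendix B]{GF}). Thus $\vol(M_g)\to\infty$.

Since $p$ is prime, the Riley polynomial of $K_g$, which defines $X^\irr(M_g)$, is irreducible over $\BQ$ \cite[Section A1]{LT}. As observed in \cite[Section 1.3]{LZ}, this forces $X^\irr(M_g)=X^\rg(M_g)$, which is condition (1).

Changing a negative crossing in the $i$-th annulus lowers $b_i$ by one. The continued fraction shows that $K(b_1,\dots,b_{2j-1},0)=K(b_1,\dots,b_{2j-2})$. So by lowering $b_{2g},b_{2g-2},\dots,b_4$ to $0$, and then $b_1$ and $b_2$ to $1$, we turn $K_g$ into $K(1,1)$. This knot bounds the plumbing of two negative Hopf bands, so it is the left-handed trefoil. Hence condition (2) holds too.

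\subsection{Proof of Corollary \ref{concordance}}
Let $K$ be one of the knots $K_g$, and let $d$ be given by Theorem \ref{conjugates} for $\ve=\vol(M_g)/2$. A $2$-bridge knot is strongly invertible, so by \cite{Mo} each $Y_n$ is the double cover of $S^3$ branched over a link $J_n$. This link is a knot because $Y_n$ is a homology sphere.

Suppose that a nontrivial integral linear combination of $J_d,J_{2d},\dots$ is concordant to a connected sum $J$ of arborescent knots. The double branched cover of the concordance is a $\BZ_2$-homology cobordism from the same combination of $Y_d,Y_{2d},\dots$ to the double branched cover $Z$ of $J$. Now $Z$ is a connected sum of graph manifolds, so $\|Z\|=0$. This contradicts Theorem \ref{main}. Hence the knots $J_d,J_{2d},\dots$ are linearly independent in the quotient.

\end{document}
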